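\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Td}{{\mathbb{T}^d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ov}{\overline}

\title{Meshfree particle approximation of global weak solutions to the compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a deterministic, meshfree particle method converges, along subsequences and globally in time, to finite energy weak solutions of the isentropic compressible Navier--Stokes equations on the torus in dimension $d=2,3$. The method is of smoothed particle hydrodynamics type, with particle shifting and an implicit viscous force. The result holds for all data of finite energy, vacuum included, and in the whole Lions--Feireisl range $\gamma>d/2$. For the smoothing length $\eps$ it suffices to use $N\ge\eps^{-d-\sigma}$ particles, with $\sigma>0$ arbitrarily small, and the exponent $d$ is optimal. Randomness enters only through an exponentially small perturbation of the initial configuration, and convergence holds almost surely. We exclude clustering of the particles by means of Liouville's formula, renormalise the continuity equation at an intermediate length scale, and recover the effective viscous flux identity by truncating a potential of the momentum. No artificial pressure is used.
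\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the approximation, by finitely many particles, of the system
\begin{equation}\label{NS}
\begin{aligned}
\partial_t\rho+\dv(\rho u)&=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma&=Lu:=\mu\Delta u+(\mu+\lambda)\nabla\dv u
\end{aligned}\tag{NS}
\end{equation}
on $\Td=\R^d/\mathbb Z^d$, where $d\in\{2,3\}$, $\mu>0$, $\nu:=2\mu+\lambda>0$ and $\gamma>d/2$. For large data the global theory of \eqref{NS} is that of weak solutions. They were constructed by Lions \cite{Lions} and, in the range $\gamma>d/2$, by Feireisl, Novotn\'y and Petzeltov\'a \cite{F01,FNP}. The recent preprints \cite{HPZ,LZ} treat existence for smaller exponents.

\smallskip
Smoothed particle hydrodynamics (SPH), which goes back to \cite{GM,Lucy}, replaces the fluid by $N$ particles and computes the forces from a density smoothed over a length $\eps$. It is widely used in astrophysics and engineering, and its convergence belongs to the first of the grand challenges listed in \cite{Grand}. For fixed $\eps$, the limit $N\to\infty$ leads to a nonlocal fluid model \cite{DGP,Evers}. The results on the joint limit compare the particles with a \emph{smooth} solution. For the Euler equations this was done by Oelschl\"ager \cite{O91} and by Franz and Wendland \cite{FW} when $\gamma=2$, and by Gwiazda, Skrzeczkowski and Wo\'znicki \cite{GSW} when $\gamma\ge2$; see \cite{GMN} for a different Lagrangian scheme. Smooth viscous flows with pressure and viscosity proportional to $\rho^2$ were derived from particles in \cite{O95,CO}. These arguments need regular data and stop when smoothness is lost. In one space dimension, where the particles are ordered, Karafyllis and Papageorgiou \cite{KP} obtained weak solutions. Among methods which use a mesh, the scheme of Karper \cite{Karper} was shown to converge to a weak solution for $\gamma>3$, whereas \cite{FL} obtains measure-valued solutions for smaller $\gamma$. As far as we know, it has been open whether a meshfree particle method can converge to the weak solutions of \eqref{NS} when $d\ge2$. We give a positive answer.

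\smallskip
Let $K_\eps$ be a mollifier and $H(z)=z^\gamma/(\gamma-1)$. For positions $x_i\in\Td$ and velocities $v_i\in\R^d$, $1\le i\le N$, the density, the momentum and the pressure force are
\begin{equation}\label{eq:fields}
\rho_\eps=\frac1N\sum_iK_\eps(\cdot-x_i),\qquad m_\eps=\frac1N\sum_iv_iK_\eps(\cdot-x_i),\qquad F_i=-\nabla K_\eps*H'(\rho_\eps)(x_i).
\end{equation}
This is the force used in \cite{GSW} and in blob methods for diffusion \cite{LMG,CEW,CESW}. To define the viscous force, let $\mathcal D(w)=\int_\Td\mu|\nabla w|^2+(\mu+\lambda)(\dv w)^2\diff x$ and set
\begin{equation}\label{eq:visc}
w_\eps=\operatorname*{argmin}_{w\in H^1(\Td;\R^d)}\Big\{\mathcal D(w)+\frac1{\eps N}\sum_i|K_\eps*w(x_i)-v_i|^2\Big\},\qquad f_i=\frac{K_\eps*w_\eps(x_i)-v_i}{\eps}.
\end{equation}
No mesh is involved, since the $f_i$ solve a finite linear system (Remark \ref{rem:linear}). The method reads
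\begin{equation}\label{SPH}
\dot x_i=v_i+\eta F_i,\qquad \dot v_i=F_i+f_i,\qquad i=1,\dots,N,\tag{SPH}
\end{equation}
where $\eta=\eps^a$ tends to zero. The term $\eta F_i$ is a form of particle shifting, a common device in SPH computations \cite{Lind,Adami}. Its continuum counterpart is the mass diffusion in Brenner's model \cite{FV}. System \eqref{SPH} conserves mass and momentum and dissipates energy.

\smallskip
Our main result is Theorem \ref{thm:main}. Suppose that
\begin{equation}\label{eq:scaling}
\eps=\eps_N\to0,\qquad N\ge\eps^{-d-\sigma},\qquad\eta=\eps^a,\qquad 0<\sigma\le1,\qquad 0<a<\sigma\,\frac{2\gamma-d}{2(\gamma+d)}.\tag{S}
\end{equation}
Take any datum of finite energy and any particle configurations approximating it, and perturb each coordinate at random by $e^{-1/(2d\eps)}$. Then, almost surely and up to subsequences,
\[
\rho_\eps\to\rho\ \text{ in }L^\gamma((0,T)\times\Td),\qquad w_\eps\rightharpoonup u\ \text{ in }L^2(0,T;H^1(\Td))\qquad\text{for all }T>0,
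\]
where $(\rho,u)$ is a renormalised finite energy weak solution of \eqref{NS}.

\smallskip
The proof has three main ingredients. The first is a gradient estimate. The force $F_i$ is consistent with $\nabla\rho^\gamma$ when $\rho_\eps$ does not oscillate on the scale $\eps$. The dissipation produced by the shifting does not guarantee this, as it vanishes when the particles cluster on a lattice. For continuum blob equations a gradient bound follows from the evolution of the entropy \cite{LMG,CEW,CESW}, but the entropy of an empirical measure is infinite. We use the volume in the $N$-particle phase space instead. Oscillations of $\rho_\eps$ make the flow of \eqref{SPH} expand volume, whereas energy sublevel sets are invariant and have finite volume. Hence oscillations can occur only for a very small set of initial configurations (Proposition \ref{prop:liouville}). The divergence of an $N$-particle vector field has been used in a related way, for a different model, in \cite{BBG}.

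\smallskip
The second ingredient is renormalisation. The compactness theory for \eqref{NS} needs a sign in the equation for every convex function of the density, but the shifting has an evident sign only for $H$. We recover the sign after a further mollification, at a scale selected by logarithmic averaging as in the Lipschitz truncation method \cite{DMS} (Proposition \ref{prop:renorm}). Here we use two tools from \cite[Sections 4.1 and 5]{CESW}: a kernel which dominates its own gradient, and the Cauchy--Schwarz estimate of a commutator divided by the square root of the mollified density.

\smallskip
The third ingredient concerns the pressure. The renormalised equation has a source which is bounded only in $L^1$, and this prevents us from using the customary test function $\nabla\Delta^{-1}b(\rho)$ in the momentum equation. We argue in the opposite direction and test the renormalised equation with bounded functions of $\Delta^{-1}\dv m_\eps$. The transport equation for this potential is classical \cite{Lions,Des}, and the truncation is of Boccardo--Murat type \cite{BM}. This yields both the equi-integrability of the pressure and the effective viscous flux identity. The strong convergence of the density then follows from the argument of \cite{F01,FNP}, adapted to the presence of a defect measure.

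\smallskip
Section \ref{sec:prelim} fixes the notation and the notion of solution. Section \ref{sec:particles} contains the estimates for \eqref{SPH}, and Section \ref{sec:renorm} the renormalisation. We pass to the limit in Section \ref{sec:limit}. Appendix \ref{sec:app} provides the initial data and two standard lemmas.

\section{Preliminaries}\label{sec:prelim}

Functions on $\Td$ are identified with periodic functions on $\R^d$. We write $Q=(0,T)\times\Td$, and $\|\cdot\|_q$ is the norm of $L^q(Q)$. Spatial and mixed norms are indicated by $L^q_x$, $L^2_tH^1_x$ and so on, and $q'$ is the conjugate exponent of $q$. We set $\langle z\rangle=\sqrt{1+|z|^2}$ and $p(z)=z^\gamma$, and we recall that
\begin{equation}\label{eq:elem}
|y-z|^\gamma\le|p(y)-p(z)|,\qquad y,z\ge0.
\end{equation}
The divergence of a matrix is taken row by row. The operators $\mathcal R_{ln}=\partial_l\partial_n\Delta^{-1}$ and the spatial Hardy--Littlewood maximal operator $\mathsf M$ are bounded on $L^q(\Td)$ for $1<q<\infty$. By Plancherel's theorem, $\mathcal D(w)\ge\min\{\mu,\nu\}\|\nabla w\|_{L^2_x}^2$.

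Let $2^*=6$ if $d=3$ and $2^*=\infty$ if $d=2$. The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{eq:transw}
\|w(\cdot+z)-w\|_{L^q_x}\le C|z|^{1-d(\frac12-\frac1q)}\|\nabla w\|_{L^2_x},\qquad 2\le q<2^*,\quad z\in\R^d.
\end{equation}
We put
\[
\alpha=2-\frac d\gamma>0,\qquad q_0=\frac{2\gamma}{\gamma+1},\qquad q_0'=2\gamma'<2^*,
\]
and we fix $q_1\in(q_0',2^*)$. For $q=q_0'$ the exponent in \eqref{eq:transw} is $\alpha/2$.

The kernel in \eqref{eq:fields} is $K_\eps=\eps^{-d}K(\cdot/\eps)$ with $\eps<1/4$, where
\begin{equation}\label{eq:K}
K\in C_c^2(B_1),\qquad K\ge0,\qquad K(-z)=K(z),\qquad\int K=1.\tag{K}
\end{equation}
Every such kernel satisfies $|\nabla K|^2\le2\|D^2K\|_{L^\infty}K$. In the proofs we also use the probability density $G(z)=c_d\,e^{-\langle z\rangle}$ and its rescalings $G_h=h^{-d}G(\cdot/h)$, for which
\begin{equation}\label{eq:G}
|\nabla G_h|\le h^{-1}G_h.
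\end{equation}

Condition \eqref{eq:scaling} implies $a<\min\{1,\alpha\}$ and $3ad/(2\gamma-d)<\min\{1-a,\sigma\}$. We may therefore fix $\theta$, and define $\xi$ and $\Lambda$, so that
\begin{equation}\label{eq:theta}
\theta>\frac d{2\gamma-d},\qquad3a\theta<\min\{1-a,\sigma\},\qquad\xi=\eta^{\theta/2},\qquad\Lambda=|\log\eps|.
\end{equation}

The initial datum $(\rho_0,m_0)$ is only required to satisfy
\begin{equation}\label{eq:data}
\rho_0\ge0,\qquad\int_\Td\rho_0\diff x=1,\qquad E_0:=\int_\Td\frac{|m_0|^2}{2\rho_0}+H(\rho_0)\diff x<\infty,
\end{equation}
with $m_0=0$ and $|m_0|^2/\rho_0:=0$ on $\{\rho_0=0\}$.

\begin{defn}[Weak solution to \eqref{NS}]\label{def:weak}
A pair $(\rho,u)$ with $\rho\ge0$ is a renormalised finite energy weak solution with datum $(\rho_0,m_0)$ if the following holds for every $T>0$.
\begin{enumerate}[label=(\roman*)]
\item $\rho\in C_w([0,T];L^\gamma)$, $\rho u\in C_w([0,T];L^{q_0})$, $u\in L^2_tH^1_x$, and $(\rho,\rho u)(0)=(\rho_0,m_0)$.
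\item System \eqref{NS} holds in the sense of distributions on $Q$.
\item For every $b\in C^1([0,\infty))$ which is constant near infinity,
\begin{equation}\label{eq:renormlimit}
\partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0
\end{equation}
in the sense of distributions on $(-1,T)\times\Td$, where $(\rho,u)=(\rho_0,0)$ for $t<0$.
\item The energy $E(t)=\int_\Td\frac12\rho|u|^2+H(\rho)\diff x$ satisfies, for all $0\le\zeta\in C^1_c([0,T))$,
\[
-\int_0^T\zeta'E\diff t+\int_0^T\zeta\,\mathcal D(u)\diff t\le\zeta(0)E_0.
\]
\end{enumerate}
\end{defn}

\begin{defn}[Initial configurations]\label{def:data}
A sequence of configurations in $(\Td\times\R^d)^N$ is \emph{well prepared} if, as $N\to\infty$,
\[
\rho_\eps\to\rho_0\text{ in }L^\gamma(\Td),\qquad m_\eps\to m_0\text{ in distributions},\qquad\frac1N\sum_i|v_i|^2\to\int_\Td\frac{|m_0|^2}{\rho_0}\diff x.
\]
A sequence of random configurations is \emph{admissible} if it is almost surely well prepared and the law of its $N$-th term has a Lebesgue density bounded by $e^{N/\eps}$.
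\end{defn}

\begin{rem}\label{rem:data}
By Lemma \ref{lem:data}, well prepared configurations exist for every datum \eqref{eq:data}, and any of them becomes admissible after an exponentially small perturbation. The exponent $d$ in \eqref{eq:scaling} cannot be lowered. Indeed, $\rho_\eps$ is supported in a set of measure at most $CN\eps^d$, so no sequence is well prepared if $N\eps^d\to0$.
\end{rem}

\section{Uniform estimates for the particle system}\label{sec:particles}

For a family $(c_i)$ attached to the particles we write $[c](y)=\frac1N\sum_ic_iK_\eps(y-x_i)$. Thus $\rho_\eps=[1]$ and $m_\eps=[v]$, and we set
\[
j_\eps=-[F],\qquad p_\eps=p(\rho_\eps).
\]
The Cauchy--Schwarz inequality gives $|[c\,\tilde c]|^2\le[|c|^2]\,[|\tilde c|^2]$ pointwise.

\subsection{Energy balance}
Let $\mathcal U=\int_\Td H(\rho_\eps)\diff y$ and $\mathcal E=\frac1{2N}\sum_i|v_i|^2+\mathcal U$.

\begin{lem}\label{lem:energy}
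The right-hand side of \eqref{SPH} is of class $C^1$, and the solutions exist for all $t\ge0$. Moreover, $Lw_\eps=[f]$, $\sum_iF_i=\sum_if_i=0$, and
\begin{equation}\label{eq:energy}
\frac{\diff\mathcal E}{\diff t}+\mathcal D(w_\eps)+\frac\eps N\sum_i|f_i|^2+\frac\eta N\sum_i|F_i|^2=0.
\end{equation}
\end{lem}

\begin{proof}
We have $F_i=-N\nabla_{x_i}\mathcal U$, and $\sum_iF_i=0$ by translation invariance. The bound
\begin{equation}\label{eq:glaeser}
|\nabla K_\eps(y-x_i)|^2\le C\eps^{-d-2}K_\eps(y-x_i)\le CN\eps^{-d-2}\rho_\eps(y)
\end{equation}
shows that $H''(\rho_\eps+\delta)\nabla K_\eps(y-x_i)\otimes\nabla K_\eps(y-x_n)$ is $O((\rho_\eps+\delta)^{\gamma-1})$ for fixed $N$ and $\eps$. Therefore $H(\rho_\eps+\delta)$ converges in $C^2$, as a function of the positions, when $\delta\downarrow0$. Hence $\mathcal U\in C^2$ even if $\gamma<2$. The same approximation justifies the integrations by parts below, in which integrands are set to zero on $\{\rho_\eps=0\}$.

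The quadratic functional in \eqref{eq:visc} is coercive on $H^1$, since $\mathcal D$ controls $\nabla w$ and the sum then controls the mean of $w$. So $w_\eps$ is unique, linear in $v$, and $C^1$ in $x$. The Euler--Lagrange equation is $Lw_\eps=[f]$, which implies $\sum_if_i=0$. Testing it with $w_\eps$ and using $v_i=K_\eps*w_\eps(x_i)-\eps f_i$, we get
\begin{equation}\label{eq:friction}
-\frac1N\sum_iv_i\cdot f_i=\mathcal D(w_\eps)+\frac\eps N\sum_i|f_i|^2\le\frac1{\eps N}\sum_i|v_i|^2,
\end{equation}
where the inequality follows by comparison with $w=0$ in \eqref{eq:visc}. This yields \eqref{eq:energy}, and global existence follows.
\end{proof}

\begin{rem}\label{rem:linear}
Let $\mathbb G$ be the periodic Green matrix of $-L$ and $\mathbb G_\eps=K_\eps*K_\eps*\mathbb G$. The viscous forces and the mean $\bar w$ of $w_\eps$ are determined by
\[
\eps f_i+\frac1N\sum_n\mathbb G_\eps(x_i-x_n)f_n=\bar w-v_i,\qquad\sum_if_i=0.
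\]
Systems of this type appear in the method of regularised Stokeslets \cite{Cortez}.
\end{rem}

\subsection{Gradient estimate for generic initial configurations}

\begin{prop}\label{prop:liouville}
Let $\bar E,T>0$. There is a constant $C$, independent of $N$, $\eps$ and $\eta>0$, such that
\begin{equation}\label{eq:grad}
\eps^2\int_0^T\!\!\int_\Td|\nabla\rho_\eps^{\gamma/2}|^2\diff y\diff t\le C\Big(\frac\eps\eta+\frac1{N\eps^d}\Big)
\end{equation}
for all initial configurations with $\mathcal E\le\bar E$ outside a set of Lebesgue measure at most $e^{-2N/\eps}$.
\end{prop}

\begin{proof}
The set $\Omega=\{\mathcal E\le\bar E\}$ is invariant under the flow $\Phi_t$ of \eqref{SPH}, and
\[
|\Omega|\le\int_{\R^{dN}}e^{N\bar E-\frac12\sum_i|v_i|^2}\diff v=e^{C_0N},\qquad C_0=\bar E+\tfrac d2\log(2\pi).
\]
We compute the divergence of the vector field. By the first inequality in \eqref{eq:glaeser}, on $\Omega$ we have
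\begin{align*}
\sum_i\Delta_{x_i}\mathcal U&=\int_\Td H'(\rho_\eps)\Delta\rho_\eps\diff y+\frac1{N^2}\sum_i\int_\Td H''(\rho_\eps)|\nabla K_\eps(y-x_i)|^2\diff y\\
&\le-\frac4\gamma\int_\Td|\nabla\rho_\eps^{\gamma/2}|^2\diff y+\frac{C}{N\eps^{d+2}}\int_\Td\rho_\eps^{\gamma-1}\diff y,
\end{align*}
and the last integral is bounded in terms of $\bar E$. The divergence in the positions is $-\eta N\sum_i\Delta_{x_i}\mathcal U$. The divergence in the velocities is the trace of the linear map $v\mapsto f$, which is at least $-dN/\eps$ by \eqref{eq:friction}. Let $I$ be the double integral in \eqref{eq:grad}, regarded as a function of the initial configuration. Liouville's formula gives
\[
\frac1N\log\det D\Phi_T\ge\frac{4\eta}\gamma I-\frac{C_1\eta T}{N\eps^{d+2}}-\frac{dT}\eps\qquad\text{on }\Omega.
\]
Let $\mathcal X\subset\Omega$ be the set where the right-hand side exceeds $C_0+2/\eps$. Since $\Phi_T$ is injective,
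\[
e^{C_0N}\ge|\Phi_T(\mathcal X)|\ge e^{C_0N+2N/\eps}|\mathcal X|.
\]
Thus $|\mathcal X|\le e^{-2N/\eps}$, and \eqref{eq:grad} holds on $\Omega\setminus\mathcal X$.
\end{proof}

\subsection{Commutator estimates}
From here until the end of Section \ref{sec:strong} the argument is deterministic. \emph{We assume \eqref{eq:scaling}, and we fix $T>0$ and a sequence of solutions of \eqref{SPH} which have well prepared initial configurations and satisfy \eqref{eq:grad}.} The sequence is labelled by $\eps$. Constants do not depend on $\eps$, and limits are taken as $\eps\to0$. We define
\[
g_\eps=[|F|^2]^{1/2},\qquad e_\eps(y)=\Big(\frac1N\sum_i|v_i-w_\eps(y)|^2K_\eps(y-x_i)\Big)^{1/2}.
\]

\begin{lem}[A priori estimates and consistency]\label{lem:cons}
The following statements hold.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} The sequences $\rho_\eps$, $m_\eps$, $w_\eps$ are bounded in $L^\infty_tL^\gamma_x$, $L^\infty_tL^{q_0}_x$, $L^2_tH^1_x$, respectively.
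\item\label{B} $|j_\eps|\le\sqrt{\rho_\eps}\,g_\eps$ and $|m_\eps-\rho_\eps w_\eps|\le\sqrt{\rho_\eps}\,e_\eps$, where $\|g_\eps\|_2^2\le C/\eta$ and $\|e_\eps\|_2^2=o(\eta)$.
\item\label{C} There are an exponent $q>1$ with $1/q\ge1/q_0+1/q_1$ and matrix fields $\Theta_\eps,\Xi_\eps$ with $\|\Theta_\eps\|_q\le C\xi^3$ and $\|\Xi_\eps\|_q\to0$, such that
\begin{gather}
\partial_t\rho_\eps+\dv m_\eps=\eta\dv j_\eps,\qquad j_\eps=\nabla p_\eps+\dv\Theta_\eps,\label{eq:mass}\\
\partial_tm_\eps+\dv(m_\eps\otimes w_\eps)+\nabla p_\eps=Lw_\eps+\dv\Xi_\eps.\label{eq:mom}
\end{gather}
\end{enumerate}
\end{lem}

\begin{proof}
The bounds on $\rho_\eps$, $m_\eps$, $\nabla w_\eps$ and $g_\eps$, and the pointwise inequalities in \ref{B}, follow from \eqref{eq:energy} and the Cauchy--Schwarz inequality. The integral $\int\rho_\eps w_\eps\diff y=\frac1N\sum_iv_i$ is bounded, and it differs from the mean of $w_\eps$ by at most $C\|\rho_\eps\|_{L^\gamma_x}\|\nabla w_\eps\|_{L^2_x}$. This proves \ref{A}.

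For a function $\varphi$ let $\mathsf O\varphi(y)=\eps^{-d}\int_{|z|\le2\eps}|\varphi(y+z)-\varphi(y)|\diff z$. Then
\begin{equation}\label{eq:osc}
|K_\eps*\varphi(x_i)-\varphi(y)|\le C\,\mathsf O\varphi(y)\qquad\text{whenever }K_\eps(y-x_i)\ne0.
\end{equation}
Since $v_i=K_\eps*w_\eps(x_i)-\eps f_i$, we have $e_\eps^2\le2\eps^2[|f|^2]+C\rho_\eps(\mathsf Ow_\eps)^2$. By \eqref{eq:energy}, H\"older's inequality and \eqref{eq:transw}, it follows that $\|e_\eps\|_2^2\le C(\eps+\eps^\alpha)=o(\eta)$. This proves \ref{B}.

An integration by parts gives $F_i=-\int K_\eps(y-x_i)\,\rho_\eps^{-1}\nabla p_\eps\diff y$. Hence, for a smooth vector field $\varphi$ and $1<q<\infty$, \eqref{eq:osc} yields
\begin{align*}
\Big|\int_\Td(j_\eps-\nabla p_\eps)\cdot\varphi\diff y\Big|&=\Big|\int_\Td\frac{\nabla p_\eps(y)}{\rho_\eps(y)}\cdot\frac1N\sum_iK_\eps(y-x_i)\big(K_\eps*\varphi(x_i)-\varphi(y)\big)\diff y\Big|\\
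&\le C\int_\Td|\nabla p_\eps|\,\mathsf O\varphi\diff y\le C\eps\|\nabla p_\eps\|_{L^q_x}\|\nabla\varphi\|_{L^{q'}_x}.
\end{align*}
By duality, $\Theta_\eps=\nabla\Delta^{-1}(j_\eps-\nabla p_\eps)$ satisfies $\|\Theta_\eps\|_q\le C_q\,\eps\|\nabla p_\eps\|_q$. Now $\nabla p_\eps=2\rho_\eps^{\gamma/2}\nabla\rho_\eps^{\gamma/2}$, so \eqref{eq:grad} and the definition of $\rho_\eps$ give
\[
\eps\|\nabla p_\eps\|_1\le C\eps^{\min\{1-a,\sigma\}/2},\qquad\eps\|\nabla p_\eps\|_\infty\le C\eps^{-d\gamma}.
\]
As $\xi^3=\eps^{3a\theta/2}$, interpolation and \eqref{eq:theta} show that $\|\Theta_\eps\|_q\le C\xi^3$ for $q$ close to $1$.

Differentiating $\rho_\eps$ and $m_\eps$ in time, we obtain \eqref{eq:mass} and \eqref{eq:mom} with
\[
\Xi_\eps+\Theta_\eps=m_\eps\otimes w_\eps-[v\otimes(v+\eta F)],\qquad|\Xi_\eps+\Theta_\eps|\le[|v|^2]^{1/2}(e_\eps+\eta g_\eps).
\]
The last expression is $O(\sqrt\eta)$ in $L^1(Q)$ and $O(\eps^{-d/2})$ in $L^2(Q)$. It therefore tends to zero in $L^q(Q)$ for $q$ close to $1$.
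\end{proof}

From now on $q$ denotes the exponent in \ref{C}. Note that $q<q_0<2$.

\section{Renormalisation of the approximate continuity equation}\label{sec:renorm}

\subsection{Choice of an intermediate scale}
We first observe that the density does not oscillate on scales much smaller than $\sqrt\eta$.

\begin{lem}\label{lem:trans}
For all $z\in\R^d$,
\[
\|p_\eps(\cdot+z)-p_\eps\|_q+\|\rho_\eps(\cdot+z)-\rho_\eps\|_\gamma^\gamma\le C\Big(\frac{|z|}{\sqrt\eta}+\xi^3\Big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:mass}, $p_\eps$ equals $\Delta^{-1}\dv j_\eps-\Delta^{-1}\dv\dv\Theta_\eps$ up to a function of time. By \ref{A} and \ref{B} we have $\|j_\eps\|_{L^2_tL^{q_0}_x}\le C/\sqrt\eta$, so the gradient of the first term is $O(1/\sqrt\eta)$ in $L^q(Q)$. The second term is $O(\xi^3)$ in $L^q(Q)$. The estimate for $\rho_\eps$ follows from \eqref{eq:elem}.
\end{proof}

For a diffusive flux $j=\nabla p(\rho)$ one has $j\cdot\nabla\rho\ge0$. The next lemma restores this property, up to a small error, after mollification at a suitable scale.

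\begin{lem}[Approximate chain rule]\label{lem:chain}
There are lengths $h=h_\eps\in[\sqrt\eta\,\xi\Lambda,\sqrt\eta\,\xi\Lambda^2]$ and functions $Y_\eps\ge0$ with
\begin{equation}\label{eq:Y}
\frac\eta{h^2}\|Y_\eps\|_2^2\to0
\end{equation}
such that $r_\eps=G_h*\rho_\eps$ has the following property. For every $k\ge1$ there are a constant $C_k$ and measurable functions $\chi_\eps:Q\to\{0,1\}$ with
\begin{equation}\label{eq:chain}
\Big|\nabla r_\eps-\chi_\eps\frac{G_h*j_\eps}{p'(r_\eps)}\Big|\le C_k\frac{Y_\eps}h\qquad\text{on }\{1/k\le r_\eps\le k\}.
\end{equation}
\end{lem}

\begin{proof}
\noindent\underline{Step 1: Selection of $h$.} Let
\[
s=\sqrt\eta\,\xi^2,\qquad P=G_s*p_\eps,\qquad\phi=(1+P)^\beta,\qquad\beta=1-\frac1{2\gamma}.
\]
Since $\gamma>d/2$, we have $1<1/\beta<d'=d/(d-1)\le2$. Lemma \ref{lem:trans} gives $\|p_\eps-P\|_1\le C\xi^2$. By \ref{B} and Jensen's inequality, $|G_s*j_\eps|\le P^{1/(2\gamma)}\tilde g$ with $\tilde g=(G_s*g_\eps^2)^{1/2}$. Thus \eqref{eq:mass} and \eqref{eq:G} imply
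\[
|\nabla\phi|\le\tilde g+\tilde\Theta,\qquad\tilde\Theta=s^{-1}G_s*|\Theta_\eps|,\qquad\|\tilde g\|_2\le\frac C{\sqrt\eta},\qquad\|\tilde\Theta\|_q\le\frac{C\xi}{\sqrt\eta}.
\]
We omit the time variable and define, for $h>0$,
\[
Y^h(x)=\min\Big\{1,\int_{\R^d}G_h(x-y)\Big(|\phi(y)-\phi(x)|^{d'}+|p_\eps-P|(y)+|\Theta_\eps|(y)\Big)\diff y\Big\}.
\]
The Sobolev--Poincar\'e inequality, together with a telescoping sum over the balls $B_{2^{-n}R}(x)$, gives
\[
\frac1{|B_R|}\int_{B_R(x)}|\phi(y)-\phi(x)|^{d'}\diff y\le C\big(R\,\mathsf M|\nabla\phi|(x)\big)^{d'}\qquad\text{for all }R>0.
\]
We sum over $R=2^nh$, $n\ge0$, using the decay of $G$. The first term in the integral defining $Y^h$ then contributes at most $C(h\,\mathsf M|\nabla\phi|(x))^{d'}$. Consequently,
\[
(Y^h)^2\le C\Big(\min\{1,h\,\mathsf M\tilde g\}^{2d'}+h\,\mathsf M\tilde\Theta+G_h*\big(|p_\eps-P|+|\Theta_\eps|\big)\Big).
\]
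For $h\ge\sqrt\eta\,\xi\Lambda$, the last two terms contribute at most $C/\Lambda$ to $\eta h^{-2}\|Y^h\|_2^2$. As $2d'>2$, the first term satisfies
\[
\int_0^\infty\frac\eta{h^2}\int_Q\min\{1,h\,\mathsf M\tilde g\}^{2d'}\diff x\diff t\,\frac{\diff h}h=C\eta\|\mathsf M\tilde g\|_2^2\le C.
\]
The interval allowed for $h$ has measure $\log\Lambda$ with respect to $\diff h/h$. It therefore contains an $h$ with $\eta h^{-2}\|Y^h\|_2^2\le C/\log\Lambda$. We fix this $h$ and put $Y_\eps=Y^h$.

\smallskip
\noindent\underline{Step 2: The pointwise estimate.} Let $\chi_\eps$ be the indicator function of $\{Y_\eps\le\kappa\}$, where $\kappa=\kappa(k)\in(0,1)$ is chosen below. Fix a point at which $r:=r_\eps(x)\in[1/k,k]$, and write $Y=Y_\eps(x)$. If $Y>\kappa$, then \eqref{eq:G} gives $|\nabla r_\eps(x)|\le k/h\le kY/(\kappa h)$, which is \eqref{eq:chain}.

Suppose that $Y\le\kappa$. Put $c=P(x)^{1/\gamma}$ and $\delta(y)=|\phi(y)-\phi(x)|$. Since $1+P=\phi^{1/\beta}$ and $1<1/\beta<d'$,
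\begin{equation}\label{eq:Pphi}
|P(y)-c^\gamma|\le C(1+c^\gamma)\big(\delta(y)+\delta(y)^{d'}\big).
\end{equation}
By Jensen's inequality and \eqref{eq:elem},
\[
|r-c|^\gamma\le\int G_h(x-y)|p_\eps(y)-c^\gamma|\diff y\le C(1+c^\gamma)\kappa^{1/d'}.
\]
We choose $\kappa$ so small that this forces $c\in[1/(2k),2k]$.

Let $p(z|c)=p(z)-p(c)-p'(c)(z-c)\ge0$, and let $\omega(\tau)=\min\{|\tau|,\tau^2\}$, which is $2$-Lipschitz. For $c$ in the above range and all $z\ge0$ we have $p(z|c)\le C_k\,\omega(z^\gamma-c^\gamma)$. This follows from Taylor's formula for $z$ near $c$, and from $c^{\gamma-1}|z-c|\le|z^\gamma-c^\gamma|$ otherwise. Moreover, \eqref{eq:Pphi} and $d'\le2$ give $\omega(P(y)-c^\gamma)\le C_k\delta(y)^{d'}$. Hence
\[
p(\rho_\eps(y)|c)\le C_k\big(\delta(y)^{d'}+|p_\eps-P|(y)\big).
\]
Since $r$ is the average of $\rho_\eps$ with respect to $G_h(x-y)\diff y$, we conclude that
\[
\int G_h(x-y)\,p(\rho_\eps(y)|r)\diff y=\int G_h(x-y)\,p(\rho_\eps(y)|c)\diff y-p(r|c)\le C_kY.
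\]
Finally, \eqref{eq:mass} and $\int\nabla G_h=0$ give the identity
\[
G_h*j_\eps(x)-p'(r)\nabla r_\eps(x)=\int\big(p(\rho_\eps(y)|r)\,\mathbb I+\Theta_\eps(y)\big)\nabla G_h(x-y)\diff y.
\]
By \eqref{eq:G}, the right-hand side is bounded by $C_kY/h$. This proves \eqref{eq:chain}.
\end{proof}

We keep this $h$ and this $r_\eps>0$ from now on. By \eqref{eq:theta} we have $(1+\theta)\alpha/2>1$, and $h/\sqrt\eta\to0$. Together with Lemma \ref{lem:trans} and Definition \ref{def:data}, this gives
\begin{equation}\label{eq:r}
h^\alpha=o(\eta),\qquad\|r_\eps-\rho_\eps\|_\gamma\to0,\qquad r_\eps(0)\to\rho_0\text{ in }L^\gamma(\Td).
\end{equation}

\subsection{The renormalised equation}
Let $\mathcal B$ be the set of functions $b\in C^2([0,\infty))$ which are affine near zero and constant near infinity.

\begin{prop}\label{prop:renorm}
For every $b\in\mathcal B$,
\begin{equation}\label{eq:renorm}
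\partial_tb(r_\eps)+\dv(b(r_\eps)w_\eps)+\big(r_\eps b'(r_\eps)-b(r_\eps)\big)\dv w_\eps=\dv A_\eps^b+B_\eps^b,
\end{equation}
where
\[
\|A^b_\eps\|_2\le C_b\sqrt\eta,\qquad\limsup_{\eps\to0}\|B_\eps^b\|_1\le C\sup_{z>0}z^{2-\gamma}|b''(z)|,
\]
and $C$ does not depend on $b$. If $b$ is convex, the positive part of $B^b_\eps$ tends to zero in $L^1(Q)$.
\end{prop}

\begin{proof}
Mollifying \eqref{eq:mass}, we get $\partial_tr_\eps+\dv(r_\eps w_\eps)=\dv J$, with $J=\eta\,G_h*j_\eps+J'$ and
\[
J'(x)=\int G_h(x-y)\Big(\rho_\eps(y)\big(w_\eps(x)-w_\eps(y)\big)+(\rho_\eps w_\eps-m_\eps)(y)\Big)\diff y.
\]
By \ref{B} and the Cauchy--Schwarz inequality,
\[
\frac{|G_h*j_\eps|^2}{r_\eps}\le G_h*g_\eps^2,\qquad\frac{|J'|^2}{r_\eps}(x)\le2\int G_h(x-y)\Big(\rho_\eps(y)|w_\eps(x)-w_\eps(y)|^2+e_\eps(y)^2\Big)\diff y.
\]
Using \eqref{eq:transw} and \eqref{eq:r}, we infer that
\begin{equation}\label{eq:J}
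\int_Q\frac{|G_h*j_\eps|^2}{r_\eps}\le\frac C\eta,\qquad\int_Q\frac{|J'|^2}{r_\eps}\le Ch^\alpha+2\|e_\eps\|_2^2=o(\eta),\qquad\int_Q\frac{|J|^2}{r_\eps}\le C\eta.
\end{equation}
The classical chain rule gives \eqref{eq:renorm} with $A^b_\eps=b'(r_\eps)J$ and $B^b_\eps=-b''(r_\eps)\nabla r_\eps\cdot J$. The bound on $A^b_\eps$ follows from \eqref{eq:J}. Choose $k$ such that $b''$ is supported in $[1/k,k]$. By \eqref{eq:chain},
\[
B^b_\eps=-r_\eps^{2-\gamma}b''(r_\eps)\,\frac{\eta\,\chi_\eps|G_h*j_\eps|^2}{\gamma\,r_\eps}+\mathbf 1_{\{1/k\le r_\eps\le k\}}\,O\Big(|G_h*j_\eps|\,|J'|+\frac{Y_\eps|J|}h\Big).
\]
The remainder tends to zero in $L^1(Q)$ by \eqref{eq:J} and \eqref{eq:Y}. The fraction in the first term is nonnegative and bounded in $L^1(Q)$ independently of $b$. Both claims on $B^b_\eps$ follow.
\end{proof}

Testing \eqref{eq:renorm} with a bounded $\varphi\in W^{1,1}(Q)$ such that $\nabla\varphi\in L^2(Q)$, we obtain
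\begin{equation}\label{eq:test}
\Big|\int_Qb(r_\eps)(\partial_t\varphi+w_\eps\cdot\nabla\varphi)\Big|\le\mathcal N_\eps(b)\|\varphi\|_\infty+C_b\sqrt\eta\,\|\nabla\varphi\|_2,
\end{equation}
where
\[
\mathcal N_\eps(b)=2\|b(r_\eps)\|_{L^\infty_tL^1_x}+\big\|\big(r_\eps b'(r_\eps)-b(r_\eps)\big)\dv w_\eps\big\|_1+\|B^b_\eps\|_1
\]
is bounded in $\eps$. Equation \eqref{eq:renorm} also shows that $\partial_tb(r_\eps)$ is bounded in $L^1_tW^{-1,1}_x$.

\section{Particle approximation for the Navier--Stokes equations}\label{sec:limit}

By Lemma \ref{lem:cons}, $\partial_t\rho_\eps$ and $\partial_tm_\eps$ are bounded in $L^q_tW^{-1,1}_x$. Along a subsequence,
\begin{equation}\label{eq:weak}
\rho_\eps\to\rho\text{ in }C_w([0,T];L^\gamma),\qquad m_\eps\to m\text{ in }C_w([0,T];L^{q_0}),\qquad w_\eps\rightharpoonup u\text{ in }L^2_tH^1_x.
\end{equation}
Lemma \ref{lem:lions} and \eqref{eq:transw} identify the limits of $\rho_\eps w_\eps$ and $m_\eps\otimes w_\eps$. Since $m_\eps-\rho_\eps w_\eps\to0$ in $L^1(Q)$ by \ref{B}, we find that
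\begin{equation}\label{eq:conv}
m=\rho u,\qquad m_\eps\otimes w_\eps\rightharpoonup\rho u\otimes u\quad\text{in }L^q(Q).
\end{equation}
We may also assume that $(\rho_\eps,\dv w_\eps)$ generates a Young measure. A bar denotes a weak limit: $\ov b$, $\ov{bp}$ and $\ov{b\dv u}$ are the limits of $b(\rho_\eps)$, $b(\rho_\eps)p_\eps$ and $b(\rho_\eps)\dv w_\eps$. By \eqref{eq:r}, $b(\rho_\eps)$ can be replaced with $b(r_\eps)$ whenever $b$ is bounded and Lipschitz and the other factor is equi-integrable. It remains to identify the limit of $p_\eps$.

\subsection{The potential of the momentum}
Let $\ell=\sqrt\eta/\Lambda$, and define
\[
\psi_\eps=\Delta^{-1}\dv(G_\ell*m_\eps),\qquad\Gamma_\eps=p_\eps-\nu\,G_\ell*\dv w_\eps.
\]

\begin{lem}\label{lem:psi}
The sequence $\psi_\eps$ is bounded in $L^\infty_tW^{1,q_0}_x$ and in $L^\infty_tL^{2+2\vartheta}_x$ for some $\vartheta>0$, and $\sqrt\eta\,\|\nabla\psi_\eps\|_2\to0$. Moreover,
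\begin{equation}\label{eq:psi}
\partial_t\psi_\eps+w_\eps\cdot\nabla\psi_\eps+\Gamma_\eps=Z_\eps,
\end{equation}
where $Z_\eps$ is bounded in $L^q(Q)$ and $\lim_{z\to0}\sup_\eps\|Z_\eps(\cdot+z)-Z_\eps\|_q=0$ for spatial translations $z$.
\end{lem}

\begin{proof}
The first two bounds follow from \ref{A} and the Sobolev embedding, since $1/q_0-1/d<1/2$. Young's inequality for convolutions gives $\|\nabla\psi_\eps\|_2\le\|G_\ell*m_\eps\|_2\le C\ell^{-d/(2\gamma)}$, which is $o(1/\sqrt\eta)$ because $d<2\gamma$.

We apply $\Delta^{-1}\dv G_\ell*$ to \eqref{eq:mom}. Summing over the component indices $l,n$, we obtain \eqref{eq:psi} with
\begin{align*}
Z_\eps={}&\int_\Td p_\eps\diff x+\big(w_\eps^n\mathcal R_{ln}-\mathcal R_{ln}w^n_\eps\big)(G_\ell*m^l_\eps)\\
&+\mathcal R_{ln}\Big(w^n_\eps\,G_\ell*m^l_\eps-G_\ell*(w_\eps^nm_\eps^l)+G_\ell*\Xi_\eps^{ln}\Big)+(p_\eps-G_\ell*p_\eps).
\end{align*}
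The second line tends to zero in $L^q(Q)$, by \eqref{eq:transw} with exponent $q_1$, by \ref{C}, and by Lemma \ref{lem:trans}. The first line is bounded in $L^q(Q)$ by H\"older's inequality, and its first term does not depend on $x$. In the commutator we split $w_\eps=(w_\eps-G_R*w_\eps)+G_R*w_\eps$. By \eqref{eq:transw}, the first part contributes $O(R^c)$ in $L^q(Q)$ for some $c>0$. Every spatial derivative of the second part is bounded in $L^2_tL^\infty_x$ for fixed $R$. The commutator of $\mathcal R_{ln}$ with a smooth function is an operator of order $-1$, so this part contributes a term bounded in $L^2_tW^{1,q_0}_x$. The claim follows by letting first $z\to0$ and then $R\to0$.
\end{proof}

\subsection{The pressure and the effective viscous flux}

\begin{prop}\label{prop:equi}
The sequence $p_\eps$ is equi-integrable on $Q$.
\end{prop}

\begin{proof}
We decrease $\vartheta$ so that $\vartheta q'\le2$, and we let $S(\tau)=\int_0^\tau\langle y\rangle^\vartheta\diff y$. Multiplying \eqref{eq:psi} by $\langle\psi_\eps\rangle^\vartheta$ and using Lemma \ref{lem:psi}, we get
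\begin{equation}\label{eq:ppsi}
\int_Qp_\eps\langle\psi_\eps\rangle^\vartheta=-\Big[\int_\Td S(\psi_\eps)\diff x\Big]_0^T+\int_QS(\psi_\eps)\dv w_\eps+\int_Q(Z_\eps+\nu\,G_\ell*\dv w_\eps)\langle\psi_\eps\rangle^\vartheta\le C.
\end{equation}
Next, let $b_k(z)=b_1(z/k)$, where $b_1$ is smooth and nondecreasing, $b_1=0$ on $[0,1]$, and $b_1=1$ on $[2,\infty)$. At every time the set $\{r_\eps>k\}$ has measure at most $1/k$. Proposition \ref{prop:renorm} therefore gives
\[
\limsup_{\eps\to0}\mathcal N_\eps(b_k)\le C(k^{-1}+k^{-1/2}+k^{-\gamma}).
\]
We apply \eqref{eq:test} with $b=b_k$ and $\varphi=\arctan\psi_\eps$. By \eqref{eq:psi} and $\sqrt\eta\,\|\nabla\psi_\eps\|_2\to0$,
\[
\limsup_{\eps\to0}\int_Q\frac{b_k(r_\eps)\,p_\eps}{\langle\psi_\eps\rangle^2}\le Ck^{-1/2}+\sup_\eps\int_{\{r_\eps>k\}}|Z_\eps+\nu\,G_\ell*\dv w_\eps|\le Ck^{-1/q'}.
\]
We use this on $\{\langle\psi_\eps\rangle\le M\}$ and \eqref{eq:ppsi} on the complement. For every $M\ge1$,
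\[
\limsup_{\eps\to0}\int_{\{r_\eps>2k\}}p_\eps\le C\big(M^2k^{-1/q'}+M^{-\vartheta}\big).
\]
The left-hand side thus tends to zero as $k\to\infty$. On $\{r_\eps\le2k\}$ we have $p_\eps\le C(k^\gamma+|\rho_\eps-r_\eps|^\gamma)$, and \eqref{eq:r} completes the proof.
\end{proof}

\begin{prop}[Effective viscous flux]\label{prop:flux}
For every $b\in\mathcal B$,
\begin{equation}\label{eq:flux}
\ov{bp}-\ov b\,\ov p=\nu\big(\ov{b\dv u}-\ov b\dv u\big)\qquad\text{a.e. in }Q.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop:equi}, $\Gamma_\eps\rightharpoonup\Gamma=\ov p-\nu\dv u$ in $L^1(Q)$. Along a subsequence, $Z_\eps\rightharpoonup Z$ in $L^q(Q)$. By Lemma \ref{lem:psi}, $\psi_\eps$ is bounded in $W^{1,1}(Q)\cap L^{2+2\vartheta}(Q)$, so it converges to $\psi=\Delta^{-1}\dv m$ in $L^2(Q)$. Writing $w_\eps\cdot\nabla\psi_\eps=\dv(\psi_\eps w_\eps)-\psi_\eps\dv w_\eps$, we pass to the limit in \eqref{eq:psi} and find
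\[
\partial_t\psi+u\cdot\nabla\psi+\Gamma=Z.
\]
In particular, $\partial_t\psi\in L^1(Q)$. We also have $\nabla\psi\in L^\infty_tL^{q_0}_x$.

Let $\tilde\psi_\eps=\psi_\eps-G_\ell*\psi$. Then $\tilde\psi_\eps\to0$ in $L^2(Q)$, and $\sqrt\eta\,\|\nabla\tilde\psi_\eps\|_2\to0$ as in Lemma \ref{lem:psi}. Since $G_\ell*\partial_t\psi\to\partial_t\psi$ in $L^1(Q)$ and $G_\ell*\nabla\psi\to\nabla\psi$ in $L^2_tL^{q_0}_x$,
\[
D_\eps:=\partial_t\tilde\psi_\eps+w_\eps\cdot\nabla\tilde\psi_\eps=(Z_\eps-Z)-(\Gamma_\eps-\Gamma)-(w_\eps-u)\cdot\nabla\psi+o(1)\quad\text{in }L^1(Q).
\]
The sequence $D_\eps$ is equi-integrable. Given $\zeta\in C_c^\infty(Q)$ and $\kappa>0$, we take $\varphi_\eps=\zeta\kappa\arctan(\tilde\psi_\eps/\kappa)$. The factor $(1+\tilde\psi_\eps^2/\kappa^2)^{-1}$ is bounded and tends to $1$ in measure. Therefore
\[
\partial_t\varphi_\eps+w_\eps\cdot\nabla\varphi_\eps-\zeta D_\eps\to0\quad\text{in }L^1(Q).
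\]
Now \eqref{eq:test} gives $\limsup_{\eps\to0}|\int_Q\zeta\,b(r_\eps)D_\eps|\le C_{b,\zeta}\,\kappa$. As $\kappa$ is arbitrary, $b(r_\eps)D_\eps\to0$ in distributions.

By Lemma \ref{lem:lions}, $b(r_\eps)(Z_\eps-Z)\rightharpoonup0$ in $L^q(Q)$ and $b(r_\eps)(w_\eps-u)\rightharpoonup0$ in $L^2_tL^{q_0'}_x$. Hence $b(r_\eps)(\Gamma_\eps-\Gamma)\to0$ in distributions. It remains to remove the mollifier from $\Gamma_\eps$. Since $\ell/\sqrt\eta\to0$ and $b$ is bounded and Lipschitz, Lemma \ref{lem:trans} shows that $G_\ell*(\zeta b(r_\eps))-\zeta b(r_\eps)\to0$ in $L^2(Q)$. Thus $\int_Q\zeta\,b(r_\eps)(G_\ell*\dv w_\eps-\dv w_\eps)\to0$, and \eqref{eq:flux} follows.
\end{proof}

\subsection{Strong convergence of the density}\label{sec:strong}
For $t<0$ we set $r_\eps=r_\eps(0)$ and $w_\eps=0$. We pass to the limit in \eqref{eq:renorm}, using Lemma \ref{lem:lions} and \eqref{eq:r}. For $b\in\mathcal B$ this gives
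\begin{equation}\label{eq:barb}
\partial_t\ov b+\dv(\ov b\,u)+\ov{(zb'-b)\dv u}=\mathfrak m_b\quad\text{on }(-1,T)\times\Td,\qquad\ov b=b(\rho_0)\text{ for }t<0.
\end{equation}
Here $\mathfrak m_b$ is a measure of total variation at most $C\sup_zz^{2-\gamma}|b''(z)|$, and $\mathfrak m_b\le0$ if $b$ is convex. Apart from this measure, the next proof follows \cite{F01,FNP}.

\begin{prop}\label{prop:strong}
The limit $(\rho,u)$ satisfies \eqref{eq:renormlimit}, and $\rho_\eps\to\rho$ in $L^\gamma(Q)$.
\end{prop}

\begin{proof}
Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, $T_1(z)=z$ on $[0,1]$, and $T_1=2$ on $[3,\infty)$. Then $T_k\in\mathcal B$, the total variation of $\mathfrak m_{T_k}$ is at most $Ck^{1-\gamma}$, and
\begin{equation}\label{eq:Tk}
\|T_k(\rho_\eps)-\rho_\eps\|_1+\|\ov{T_k}-\rho\|_1+\|T_k(\rho)-\rho\|_1\le Ck^{1-\gamma}.
\end{equation}

\noindent\underline{Step 1: Amplitude of the oscillations.} Let $W_k$ be the weak limit of $|T_k(\rho_\eps)-T_k(\rho)|^{\gamma+1}$. By \eqref{eq:elem}, this sequence is bounded above by $(p_\eps-p(\rho))(T_k(\rho_\eps)-T_k(\rho))$. Since $\ov p\ge p(\rho)$ and $\ov{T_k}\le T_k(\rho)$, Proposition \ref{prop:flux} gives
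\begin{equation}\label{eq:W}
W_k\le\ov{T_kp}-\ov{T_k}\,\ov p+(\ov p-p(\rho))(\ov{T_k}-T_k(\rho))\le\nu\big(\ov{T_k\dv u}-\ov{T_k}\dv u\big).
\end{equation}
The right-hand side is the weak limit of $\nu(T_k(\rho_\eps)-T_k(\rho))\dv(w_\eps-u)$. As $\gamma+1>2$, we obtain $\int_QW_k\le C(\int_QW_k)^{1/(\gamma+1)}$. Hence, uniformly in $k$,
\begin{equation}\label{eq:Wbound}
\int_QW_k+\|\ov{T_k}-T_k(\rho)\|_{\gamma+1}+\limsup_{\eps\to0}\|T_k(\rho_\eps)-\ov{T_k}\|_{\gamma+1}\le C.
\end{equation}

\noindent\underline{Step 2: The limit is renormalised.} Let $b\in C^1([0,\infty))$ with $b'=0$ on $[M,\infty)$, and let $R_k=\ov{(T_k-zT_k')\dv u}$. We apply Lemma \ref{lem:DL} to equation \eqref{eq:barb} for $T_k$. The distribution
\[
\partial_tb(\ov{T_k})+\dv(b(\ov{T_k})u)+\big(\ov{T_k}\,b'(\ov{T_k})-b(\ov{T_k})\big)\dv u-b'(\ov{T_k})R_k
\]
is then a measure of total variation at most $C_bk^{1-\gamma}$. Let $k\ge2M$. We have $0\le T_k-zT_k'\le2k\mathbf 1_{\{z\ge k\}}$, and on the set $\{\rho_\eps\ge k,\ \ov{T_k}\le M\}$ we have $T_k(\rho_\eps)-\ov{T_k}\ge k/2$. By \eqref{eq:Wbound} and Chebyshev's inequality,
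\[
\int_{\{\ov{T_k}\le M\}}|R_k|\le Ck\limsup_{\eps\to0}\big|\{\rho_\eps\ge k,\ \ov{T_k}\le M\}\big|^{1/2}\le Ck^{(1-\gamma)/2}.
\]
Letting $k\to\infty$ and using \eqref{eq:Tk}, we obtain \eqref{eq:renormlimit}.

\smallskip
\noindent\underline{Step 3: Conclusion.} Let $\pi\in C^1([0,\infty))$ be nondecreasing, zero near the origin and constant near infinity. The function $b(z)=-z\int_z^\infty\pi(y)y^{-2}\diff y$ belongs to $\mathcal B$, is convex, and satisfies $zb'-b=\pi$. Subtracting \eqref{eq:renormlimit} from \eqref{eq:barb} and integrating in space, we get
\[
\frac{\diff}{\diff t}\int_\Td\big(\ov b-b(\rho)\big)\diff x+\int_\Td\big(\ov{\pi\dv u}-\pi(\rho)\dv u\big)\diff x\le0
\]
in the sense of distributions on $(-1,T)$. The function $\ov b-b(\rho)$ is nonnegative and vanishes for $t<0$. Therefore $\int_Q\ov{\pi\dv u}\le\int_Q\pi(\rho)\dv u$. By uniform approximation, this also holds for $\pi=T_k$. Combining it with \eqref{eq:W}, we arrive at
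\[
\int_QW_k\le\nu\int_Q\big(T_k(\rho)-\ov{T_k}\big)\dv u\le C\|T_k(\rho)-\ov{T_k}\|_2.
\]
The right-hand side tends to zero as $k\to\infty$, by interpolation between \eqref{eq:Tk} and \eqref{eq:Wbound}. In view of \eqref{eq:Tk}, $\rho_\eps\to\rho$ in $L^1(Q)$. Proposition \ref{prop:equi} and Vitali's theorem give convergence in $L^\gamma(Q)$.
\end{proof}

\subsection{Convergence of the method}

\begin{thm}[Particle approximation to \eqref{NS}]\label{thm:main}
Let $d\in\{2,3\}$, $\gamma>d/2$, $\mu>0$ and $2\mu+\lambda>0$, and assume \eqref{eq:K} and \eqref{eq:scaling}. Let $(\rho_0,m_0)$ satisfy \eqref{eq:data}, and consider the solutions of \eqref{SPH} with admissible initial configurations. Then, almost surely, every subsequence has a further subsequence such that, for all $T>0$,
\begin{gather*}
\rho_\eps\to\rho\quad\text{in }L^\gamma((0,T)\times\Td)\text{ and in }C_w([0,T];L^\gamma),\\
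m_\eps\to\rho u\quad\text{in }C_w([0,T];L^{q_0}),\qquad w_\eps\rightharpoonup u\quad\text{in }L^2(0,T;H^1),
\end{gather*}
where $(\rho,u)$ is a renormalised finite energy weak solution of \eqref{NS} with datum $(\rho_0,m_0)$. Moreover, narrowly on $[0,T]\times\Td\times\R^d$,
\begin{equation}\label{eq:mono}
\diff t\otimes\frac1N\sum_i\delta_{(x_i(t),v_i(t))}\to\rho(t,x)\diff t\diff x\otimes\delta_{u(t,x)}.
\end{equation}
\end{thm}

\begin{proof}
We apply Proposition \ref{prop:liouville} with $\bar E=E_0+1$ and $T\in\mathbb N$. By admissibility, the $N$-th initial configuration lies in the exceptional set with probability at most $e^{-N/\eps}$. By the Borel--Cantelli lemma, the following holds almost surely: the configurations are well prepared and, for every $T\in\mathbb N$, estimate \eqref{eq:grad} is valid for all large $N$. We fix such a realisation.

A diagonal argument in $T$, together with \eqref{eq:weak}, \eqref{eq:conv} and Proposition \ref{prop:strong}, gives the convergence of the fields and properties (i) and (iii) of Definition \ref{def:weak}. Since $\eta j_\eps\to0$, $\Xi_\eps\to0$ and $p_\eps\to\rho^\gamma$ in $L^1(Q)$, we can pass to the limit in \eqref{eq:mass} and \eqref{eq:mom}. This is (ii).

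We have $|[|v|^2]-m_\eps\cdot w_\eps|\le[|v|^2]^{1/2}e_\eps$, which tends to zero in $L^1(Q)$. By \eqref{eq:conv},
\begin{equation}\label{eq:kin}
\frac1N\sum_i|v_i|^2\rightharpoonup\int_\Td\rho|u|^2\diff x\quad\text{in }L^1(0,T).
\end{equation}
Hence $\mathcal E\rightharpoonup E$ in $L^1(0,T)$, while $\mathcal E(0)\to E_0$. Multiplying \eqref{eq:energy} by $\zeta$ and using the weak lower semicontinuity of $\mathcal D$, we obtain (iv).

The measures in \eqref{eq:mono} have bounded second moments in $v$, so they are tight. Any limit point has density $\rho$ and momentum $\rho u$. By \eqref{eq:kin}, its second moment in $v$ is at most $\int_Q\rho|u|^2$. Its conditional variance in $v$ therefore vanishes, which proves \eqref{eq:mono}.
\end{proof}

\begin{rem}
The whole sequence converges on any time interval on which the weak solution is unique, for instance when weak--strong uniqueness \cite{FJN} applies. The theorem concerns the system in continuous time, with exact evaluation of the integrals in \eqref{eq:fields} and \eqref{eq:visc}. The proof uses the shifting in an essential way and says nothing about $\eta=0$. We do not claim that the range of $a$ in \eqref{eq:scaling} is optimal.
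\end{rem}

\appendix
\section{Auxiliary results}\label{sec:app}

\subsection{Initial configurations}

\begin{lem}\label{lem:data}
Assume \eqref{eq:data}, $\eps\to0$ and $N\eps^d\to\infty$. Then a well prepared sequence exists. If independent random variables, uniform on $[0,e^{-1/(2d\eps)}]$, are added to the $2dN$ coordinates of any well prepared sequence, the resulting sequence is admissible.
\end{lem}

\begin{proof}
Let the $x_i$ be independent with law $\rho_0$, and let $v_i=(m_0/\rho_0)(x_i)$. By the law of large numbers, $\frac1N\sum_i|v_i|^2\to\int|m_0|^2/\rho_0$ and $m_\eps\to m_0$ in $H^{-d}(\Td)$, in probability. If $\gamma\le2$, we use
\[
\mathbb E\|\rho_\eps-K_\eps*\rho_0\|^2_{L^2_x}\le C(N\eps^d)^{-1}.
\]
If $\gamma>2$, Rosenthal's inequality gives
\[
\mathbb E\|\rho_\eps-K_\eps*\rho_0\|_{L^\gamma_x}^\gamma\le C\int_\Td\Big(\frac{K_\eps^2*\rho_0}N\Big)^{\gamma/2}+\frac{K_\eps^\gamma*\rho_0}{N^{\gamma-1}}\diff x\le C\big((N\eps^d)^{-\gamma/2}+(N\eps^d)^{1-\gamma}\big).
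\]
All three errors in Definition \ref{def:data} thus tend to zero in probability. Choosing a suitable realisation for each $N$, we get a well prepared sequence.

The perturbation changes $\rho_\eps$, $m_\eps$ and the kinetic energy by at most $C\eps^{-d-1}e^{-1/(2d\eps)}$, uniformly. The density of the perturbed configuration is at most $(e^{1/(2d\eps)})^{2dN}=e^{N/\eps}$.
\end{proof}

\subsection{Products and renormalisation}

\begin{lem}[{\cite[Lemma 5.1]{Lions}}]\label{lem:lions}
Let $1<s_1,s_2<\infty$, $f_n\rightharpoonup f$ in $L^{s_1}_tL^{s_2}_x$ and $g_n\rightharpoonup g$ in $L^{s_1'}_tL^{s_2'}_x$. Assume that $\partial_tf_n$ is bounded in $L^1_tW^{-1,1}_x$ and that $g_n(t,x+z)-g_n(t,x)\to0$ in $L^{s_1'}_tL^{s_2'}_x$ as $z\to0$, uniformly in $n$. Then $f_ng_n\to fg$ in the sense of distributions.
\end{lem}

\begin{lem}\label{lem:DL}
On $(-1,T)\times\Td$, let $0\le\varrho\in L^\infty$, $u\in L^2_tH^1_x$ and $R\in L^1$. Suppose that $\partial_t\varrho+\dv(\varrho u)=R+\mathfrak m$ for a measure $\mathfrak m$ of finite total variation $\|\mathfrak m\|$. If $b\in C^1([0,\infty))$ has bounded derivative, then
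\[
\partial_tb(\varrho)+\dv(b(\varrho)u)+(\varrho b'(\varrho)-b(\varrho))\dv u-b'(\varrho)R
\]
is a measure of total variation at most $\|b'\|_{L^\infty}\|\mathfrak m\|$.
\end{lem}

\begin{proof}
By the commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL}, $\dv((K_\delta*\varrho)u)-K_\delta*\dv(\varrho u)\to0$ in $L^1$ as $\delta\to0$. For fixed $\delta$, the function $K_\delta*\varrho$ and its spatial gradient are bounded. A further mollification in time, on a sufficiently small scale, therefore produces an arbitrarily small commutator in $L^1_{\rm loc}$. We obtain uniformly bounded $C^1$ functions $\varrho_n\to\varrho$ a.e. such that
\[
\partial_t\varrho_n+\dv(\varrho_nu)=R_n+\mathfrak m_n,\qquad R_n\to R\text{ in }L^1_{\rm loc},\qquad\|\mathfrak m_n\|_{L^1}\le\|\mathfrak m\|.
\]
We multiply by $b'(\varrho_n)$ and let $n\to\infty$.
\end{proof}

\end{document}
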